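\documentclass[11pt,twoside]{article}
\usepackage{latexsym,amssymb,amsmath}
\def\RR{{\bf R}}
\def\ZZ{{\bf Z}}
\def\FF{{\bf F}}
\def\PP{{\bf P}}
\def\SS{{\bf S}}
\def\cL{{\cal L}}
\def\eps{\varepsilon}
\def\pn{\medskip\par\noindent}
\newcommand{\Pf}{\noindent{\em Proof}. }
\newcommand{\EPf}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{The degree of polynomial and algebraic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the degree of a knot can grow with its crossing number $N$.
Every nontrivial knot has a polynomial parametrization of degree at most $2N-1$.
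It is also the whole real locus of a nonsingular algebraic curve of degree
$O(N^{2/3})$, which is defined by three equations of degree $O(N^{1/3})$.
The exponents $1$, $2/3$ and $1/3$ are optimal.
Almost all rational knots need polynomial parametrizations of degree at least $cN/\log N$.
\pn {\bf keywords:} polynomial knots, real algebraic knots, Chebyshev polynomials,
determinantal curves, rational knots
\end{abstract}

\begin{center}
\parbox{12cm}{\small\tableofcontents}
\end{center}

\section{Introduction}
We are interested in the smallest degree in which a knot can be described by polynomials.
Vassiliev and Shastri showed that every knot type has a polynomial parametrization
$\RR\to\RR^3\subset\SS^3$ (\cite{Va,Sh}), and Koseleff and Pecker obtained such
parametrizations from the Chebyshev polynomials $T_n$ (\cite{KP1}).
\pn
For a rational (two-bridge) knot of crossing number $N$, they found parametrizations
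of degree $(3,b,c)$ with $b+c=3N$ (\cite{KP2}). With Brugall\'e they proved that
$b+c\ge 3N$ whenever the first coordinate is a cubic (\cite{BKP}).
This leaves two questions. What degree suffices for an arbitrary knot?
And could curves of another kind do much better than these?
\pn
We shall compare three notions of degree.
\begin{definition}
Let $K$ be a knot.
\begin{itemize}
\item Its polynomial degree $d(K)$ is the least degree of a polynomial embedding
$\RR\to\RR^3$ whose closure in $\SS^3$ is isotopic to $K$.
\item Its algebraic degree $\delta(K)$ is the least degree of a nonsingular irreducible
real algebraic curve in $\PP^3$ whose real locus is contained in $\RR^3$ and isotopic to $K$.
\item Its implicit degree $e(K)$ is the least $e$ such that the common zero set in $\RR^3$
of some real polynomials of degree at most $e$ is a smooth knot isotopic to $K$.
\end{itemize}
\end{definition}
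Counting the nodes of a plane projection shows that $d(K)$ and $\delta(K)$ are at least $\sqrt{2N}$.
Durfee and O'Shea also bounded $d(K)$ from below by the superbridge index (\cite{DO}).
Real algebraic knots of low degree were classified by Bj\"orklund (\cite{Bj}).
D'Mello and Mishra construct them by gluing lines and conics (\cite{DM}), and
Bode and Dennis derive equations for a knot from a braid (\cite{BD}).
To our knowledge, no published bound valid for all knots is linear in $N$ for $d(K)$,
or sublinear for $\delta(K)$ or $e(K)$.
\pn
We find the exact order of growth of the three invariants.
Throughout, $c$ and $c'$ denote positive absolute constants, whose values may change.
\pn
In section {\bf \ref{poly}.} we study polynomial parametrizations.
\pn
{\bf Theorem \ref{thpoly}.}\\
{\em Every nontrivial knot of crossing number $N$ satisfies $d(K)\le 2N-1$.
The sum of $k$ trefoils satisfies $d(K)\ge 2k+3$.}
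\pn
The upper bound is a short consequence of a theorem of Even-Zohar, Hass, Linial and Nowik
on petal diagrams (\cite{EHLN}). The same argument gives the exact degree of the torus
knots $T(p,q)$, $p<q<2p$. We then show that almost all rational knots have
$d(K)\ge cN/\log N$. For these knots, the parametrizations of \cite{KP2} are therefore
optimal up to a logarithmic factor, with no assumption on the first coordinate.
\pn
In section {\bf \ref{alg}.} we show that curves of higher genus do much better.
This is our main result.
\pn
{\bf Theorem \ref{thalg}.}\\
{\em Every nontrivial knot of crossing number $N$ satisfies
$$\delta(K)\le c\,N^{2/3},\qquad e(K)\le c\,N^{1/3}.$$}
The curve is the locus where a $2\times3$ matrix of polynomials has rank one.
In the other direction we prove a restriction of Harnack type, which holds for all space curves.
\pn
{\bf Theorem \ref{thlow}.}\\
{\em If a knot $K\subset\RR^3$ consists of nonsingular points of an irreducible real
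algebraic curve of degree $d$, then the first Betti number modulo $3$ of its double
branched cover is at most $c\,d^{3/2}$.}
\pn
Together these results give:
\pn
{\bf Corollary \ref{orders}.}\\
{\em Among the knots with at most $N\ge3$ crossings, the largest values of $d(K)$,
$\delta(K)$ and $e(K)$ are of order $N$, $N^{2/3}$ and $N^{1/3}$, up to constant factors.}
\pn
In section {\bf \ref{proofs}.} we prove the topological result on which
Theorem \ref{thalg} rests: a knot with $N$ crossings fits into a lattice cube of side
$O(N^{1/3})$. Planar separators were first used to build lattice knots by
Diao, Ernst, Por and Ziegler, who obtained knots of length $O(N\log^5N)$ (\cite{DEPZ}).
The recursive subdivision of boxes comes from circuit layout (\cite{Le}).
\pn
We do not find the best constants. Nor do we improve the lower bound of order $\sqrt N$
for any explicit family of rational knots, such as the torus knots $T(2,N)$.

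\section{Polynomial knots}\label{poly}
\subsection{Petal diagrams and Chebyshev polynomials}
A petal diagram with $p$ petals ($p$ odd) is a projection of a knot with a single multiple
point $O$ and no nested loops (\cite{Ad}). The $p$ strands through $O$ follow $p$ lines,
which cut the plane into $2p$ sectors. Every second sector contains one loop, joining two
consecutive strands. The knot is determined by the heights of the strands above $O$.
The least possible $p$ is the petal number $p(K)$.

\begin{proposition}\label{petal}
A knot with a petal diagram with $n+1$ petals has a parametrization
$$x=T_n(t),\quad y=t\,T_n(t),\quad z=C(t),\qquad \deg C\le n-1 .$$
In particular $d(K)\le p(K)$.
\end{proposition}
\Pf
Number the strands $0,1,\ldots,n$ along the knot, starting with the highest one, and let
$h_j$ be their heights. We choose the orientation of the knot and rotate the diagram so that:
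strand $0$ lies over the $y$-axis, the slopes of the strands $1,\ldots,n$ increase, and the
loop leaving strand $j$ lies in the half-plane $(-1)^jx>0$.
Then we push the point of strand $0$ that lies above $O$ up to $\infty$.

Let $t_1<\cdots<t_n$ be the roots of $T_n$, and put $t_0=-\infty$, $t_{n+1}=+\infty$.
Choose $C$ with $C(t_j)=h_j$ for $1\le j\le n$.
The curve meets the $z$-axis exactly for $t=t_j$, and elsewhere $y/x=t$.
Since the $h_j$ are distinct and the roots are simple, it is embedded.

The arc $t_j<t<t_{j+1}$ lies in the wedge $t_j<y/x<t_{j+1}$, $(-1)^jx>0$, because $n$ is even.
It meets each vertical half-plane of this wedge once, so it can be isotoped into one of them.
The same is true of the loops of the petal diagram.
The two knots thus have the same arc presentation, and they are isotopic.
\EPf

\begin{example}
At the four roots of $T_4$, the values of $T_3$ are in the order $2,4,1,3$.
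This is the petal diagram of the trefoil, with heights $5,2,4,1,3$.
Since $2tT_4=T_5+T_3$, we recover the harmonic trefoil $(T_3,T_4,T_5)$.
\end{example}

We shall use two facts about the superbridge index $sb(K)$.
Durfee and O'Shea proved that $sb(K)\le\frac12(d(K)+1)$ (\cite[Proposition 14]{DO}).
Kuiper proved that $sb(K)$ exceeds the bridge number of a nontrivial knot, and that
$sb(T(p,q))=\min(2p,q)$ for $2\le p<q$ (\cite{Ku}).

\begin{theorem}\label{thpoly}
Every nontrivial knot of crossing number $N$ satisfies $d(K)\le 2N-1$.
The sum of $k$ trefoils satisfies $d(K)\ge 2k+3$.
\end{theorem}
\Pf
By \cite{EHLN} we have $p(K)\le 2N-1$, and we apply Proposition \ref{petal}.
The sum of $k$ trefoils has bridge number $k+1$ by Schubert's theorem, hence $sb(K)\ge k+2$.
\EPf

\begin{corollary}
If $2\le p<q<2p$ are coprime, then $d(T(p,q))=2q-1$.
\end{corollary}
\Pf
Nie proved that the petal number of $T(p,q)$ is at most $2q-2\lfloor q/p\rfloor+1$
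(\cite{Ni}), which here is $2q-1$. On the other hand, the superbridge index is $q$.
\EPf

\subsection{Rational knots}
\begin{proposition}\label{count}
For $d\ge2$, at most $d^{cd}$ knots have $d(K)\le d$. Consequently, all but an exponentially
small fraction of the rational knots of crossing number $N$ have $d(K)\ge c'N/\log N$.
\end{proposition}
\Pf
Consider a polynomial knot of degree $m\ge2$. After a linear change of coordinates
preserving the orientation, $z$ is monic of degree $m$.
Such triples $(x,y,z)$ form an affine space $E$ of dimension $3m+2$.
Outside a compact set, the curve consists of two strands that are monotone in $z$, and their
twisting does not affect the knot. Hence the knot type is locally constant on the set of
embeddings in $E$.

A triple is an embedding unless the three divided differences
$$\frac{x(t)-x(s)}{t-s},\quad\frac{y(t)-y(s)}{t-s},\quad\frac{z(t)-z(s)}{t-s}$$
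have a common zero. These equations define a complex variety of dimension $3m+1$ and degree
at most $m^3$ in the variables $(x,y,z,s,t)$. Its projection is contained in a real
hypersurface of $E$ of degree at most $2m^3$. By Warren's theorem (\cite{Wa}), the complement
of this hypersurface has at most $(cm^3)^{3m+2}$ components.
Every knot type of degree $m$ occurs on one of them.

Finally, there are at least $c\,2^N$ rational knots of crossing number $N$ (\cite{ES}).
If $d\le c'N/\log N$ with $c'$ small, then $d^{cd}\le 2^{N/2}$.
\EPf

\section{Algebraic knots}\label{alg}
A lattice knot is a knot made of unit edges of $\ZZ^3$.
The following result is the main step in our construction.

\begin{theorem}\label{cube}
Every nontrivial knot of crossing number $N$ is isotopic to a lattice knot in a cube
$[0,n]^3$ with $n\le cN^{1/3}$.
\end{theorem}
\Pf See section \ref{proofs}. \EPf

\subsection{Determinantal curves}
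Let $V$ be the space of real $2\times3$ matrices of rank $2$.
It retracts onto the Stiefel manifold $SO(3)$, so $\pi_1(V)=\ZZ/2$ and $\pi_2(V)=0$.
The matrices of rank $1$ form a submanifold of codimension $2$. Put
$$\mu(u,v)=\begin{pmatrix}1&0&0\\0&u&v\end{pmatrix},\qquad M_0=\mu(1,0).$$
The loop $\lambda(\theta)=\mu(\cos\theta,\sin\theta)$ generates $\pi_1(V)$.

We say that a smooth matrix-valued map $M$ is {\em regular} if it never vanishes and is
transverse to the matrices of rank $1$. Its {\em locus} is the curve where it has rank $1$.
The {\em dual cubes} are the unit cubes centred at the points of $\ZZ^3$.

\begin{lemma}\label{local}
There is a finite list of smooth maps on the unit cube with the following property.
For every lattice knot $K\subset[0,n]^3$, there is a regular map $M$ on $\RR^3$ such that:
its locus is isotopic to $K$; it equals $M_0$ outside $[-1,n+1]^3$; and its restriction to
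each dual cube is a translate of a map of the list.
\end{lemma}
\Pf
Choose a set $F$ of lattice squares in $[0,n]^3$ whose boundary modulo $2$ is $K$.
We define $M$ on the cells of the dual tiling, by increasing dimension.
At the vertices we put $M=M_0$. Along an edge, $M$ describes the loop $\lambda$ if the edge
crosses $F$, and is constant otherwise.

The loop obtained on the boundary of a face is nontrivial in $V$ if and only if $K$ crosses
this face. If it is trivial, we extend $M$ to the face with values in $V$.
If not, we put $M=\mu(u,v)$ near the centre of the face, in local coordinates $(u,v)$,
and extend $M$ to the remaining annulus with values in $V$.

On a dual cube disjoint from $K$, the map extends with values in $V$ because $\pi_2(V)=0$.
Any other dual cube meets $K$ in an unknotted arc joining the centres of two faces.
We round its corner if it has one, and take coordinates $(u,v,s)$ on a thin tube around it.
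The action $M\mapsto AMB$ of the connected group $SO(2)\times SO(3)$ realizes the rotations
of $(u,v)$. It also realizes a reflection, since
$$\mu(u,-v)=(-I)\,\mu(u,v)\,{\rm diag}(-1,-1,1).$$
Hence we can put $M=A(s)\,\mu(u,v)\,B(s)$ on the tube, in agreement with the values already
chosen at both ends.

The rest of the cube is a solid torus, and $M$ maps its boundary into $V$.
The boundary of a meridian disc runs once along the tube. Multiplying $B(s)$ by a
noncontractible loop of $SO(3)$ changes the class of this curve in $\pi_1(V)$, so we may
suppose that the class is trivial. Then $M$ extends to the disc, and to the remaining ball,
with values in $V$.

We make all these extensions smooth, and constant in the directions normal to each cell
near that cell. We choose them once for each pattern of edges crossing $F$, with the
constant extension for the empty pattern. There are finitely many patterns.
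\EPf

\begin{theorem}\label{thalg}
Every nontrivial knot of crossing number $N$ satisfies
$$\delta(K)\le c\,N^{2/3},\qquad e(K)\le c\,N^{1/3}.$$
\end{theorem}
\Pf
Take $K\subset[0,n]^3$ as in Theorem \ref{cube}, and $M$ as in Lemma \ref{local}.
The list is finite, so the first two derivatives of $M$ are bounded by an absolute constant.
For the same reason there is an absolute constant $\eps>0$ such that every map $M'$ with
$\|M'-M\|_{C^1}\le\eps$ is regular, and has rank $2$ outside $[-1,n+1]^3$.
The same then holds along the segment from $M$ to $M'$, so the locus of $M'$ is isotopic to $K$.

The map $X\mapsto M(nX)$ is constant outside a fixed cube. It extends to $\RR\PP^3$, and lifts
to an even map $G$ on the unit sphere $\SS^3$, with
$$\|\nabla G\|_\infty\le cn,\qquad \|\nabla^2G\|_\infty\le cn^2.$$
For every even $m$ there is a nonnegative zonal polynomial kernel on $\SS^3$, of degree at
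most $m$, with mass $1$ and first moment $O(1/m)$ (the Jackson kernel, see \cite{NS}).
Let $P$ be the convolution of $G$ with this kernel. Convolution commutes with the
infinitesimal rotations, which span the tangent spaces. Therefore
$$\|P-G\|_\infty\le cn/m,\qquad \|\nabla(P-G)\|_\infty\le cn^2/m.$$
As $P$ is even, it is the restriction of a matrix of homogeneous polynomials of degree $m$.

Take $m=c'n$, where $c'$ is a large even integer. In the original coordinates, $P$ becomes a
map within $\eps/2$ of $M$ in the $C^1$ norm, and it has rank $2$ on the plane at infinity.
So the real points of $\PP^3$ where $P$ has rank at most $1$ form a knot in $\RR^3$ isotopic
to $K$. This remains true after a small change of the coefficients.

A general $2\times3$ matrix of forms of degree $m$ drops rank along a nonsingular curve of
$\PP^3$, by Bertini's theorem. This curve is arithmetically Cohen--Macaulay, hence connected,
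and it has degree $3m^2$ by the Thom--Porteous formula (\cite[Chapter 14]{Fu}).
Real matrices near $P$ are Zariski dense, so we may suppose that $P$ is general.
We get $\delta(K)\le3m^2$. The three minors of $P$ give $e(K)\le2m$.
\EPf

\subsection{A lower bound}
Let $r(K)$ be the dimension of the first homology, with coefficients in $\FF_3$, of the double
cover of $\SS^3$ branched along $K$. Let $\cL$ be the local system of rank one over $\FF_3$ on
$U=\RR^3\setminus K$ whose monodromy along a meridian is $-1$.
Splitting the homology of the cover under the deck transformation, and using
Poincar\'e duality, we have
$$r(K)=\dim H_1(U;\cL)=\dim H^2_c(U;\cL).$$

\begin{lemma}\label{morse}
If $f\ne0$ is a real polynomial of degree $D$ on $\RR^3$, then $\{f\ne0\}$ has the homotopy
type of a complex with at most $(D+1)^3$ cells.
\end{lemma}
\Pf
For $a\in\RR^3$ and $s>0$, the function
$$(D+1)\log(s+|X-a|^2)-\log f(X)^2$$
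is proper and bounded below on $\{f\neq0\}$. Its gradient at a given point is a submersion in
the variables $(a,s)$. By Sard's theorem it is a Morse function for almost all $(a,s)$.
Its critical points are then simple solutions of
$$(D+1)f\cdot(X-a)=(s+|X-a|^2)\,\nabla f.$$
These are three equations of degree at most $D+1$, and we conclude by B\'ezout's theorem.
\EPf

The next proof starts with the classical observation that a space curve of degree $d$ lies on
a surface of degree $O(\sqrt d)$.

\begin{theorem}\label{thlow}
If a knot $K\subset\RR^3$ consists of nonsingular points of an irreducible real algebraic
curve of degree $d$, then $r(K)\le c\,d^{3/2}$.
Moreover, every knot satisfies $r(K)\le(2e(K)+1)^3$.
\end{theorem}
\Pf
A polynomial of degree at most $D$ that vanishes at $dD+1$ points of $K$ vanishes on the
whole curve. If $D^2\ge6d$, then $\binom{D+3}{3}>dD+1$, so there is a nonzero polynomial of
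this kind. Choose such an $f$ of least degree $D\le\sqrt{6d}+1$. It is irreducible over $\RR$.
Let $g$ be a nonzero partial derivative of $f$. It is coprime to $f$, and by minimality it
does not vanish on the curve. Hence $g$ has at most $dD$ zeros on $K$.

We split $U$ into three sets:
$$U_3=\{f\ne0\},\qquad U_2=\{f=0,\ g\ne0\}\setminus K,\qquad U_1=\{f=g=0\}\setminus K.$$
The exact sequences of cohomology with compact supports give
$$r(K)\le\dim H^2_c(U_3;\cL)+\dim H^2_c(U_2;\cL)+\dim H^2_c(U_1;\cL).$$
The last term is zero, since $\dim U_1\le1$.
The first is $\dim H_1(U_3;\cL)$, which is at most $(D+1)^3$ by Lemma \ref{morse}.
The second is at most the number of components of the surface $U_2$.

The smooth surface $\{f=0,\ g\ne0\}$ is the increasing union of the compact sets
$\{f=0,\ g^2\ge1/k,\ |X|^2\le k\}$. By Milnor's theorem (\cite{Mi}) each of them has at most
$cD^3$ components, and so has the surface. We obtain $U_2$ by removing a closed
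one-dimensional submanifold with at most $dD+1$ components. Each of these adds at most one
component to the complement. Altogether
$$r(K)\le cD^3+dD+1\le c'd^{3/2}.$$

Finally, if $K$ is defined by equations of degree at most $e$, it is the zero set of a sum of
squares $f$ of degree at most $2e$. Then $U=\{f\ne0\}$, and Lemma \ref{morse} applies directly.
\EPf

\begin{corollary}\label{orders}
Among the knots with at most $N\ge3$ crossings, the largest values of $d(K)$, $\delta(K)$ and
$e(K)$ are of order $N$, $N^{2/3}$ and $N^{1/3}$, up to constant factors.
\end{corollary}
\Pf
The upper bounds are Theorems \ref{thpoly} and \ref{thalg}.
The sum of $k=\lfloor N/3\rfloor$ trefoils has at most $N$ crossings, and $r(K)=k$.
Theorems \ref{thpoly} and \ref{thlow} give the lower bounds.
\EPf

\begin{example}[Rational knots]
Every rational knot of crossing number $N$ has $\delta(K)\le cN^{2/3}$, while almost all of
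them have $d(K)\ge c'N/\log N$. In particular, at least $\exp(c\,d^{3/2})$ knots have algebraic
degree at most $d$ when $d$ is large, and at most $\exp(c'd\log d)$ have polynomial degree at
most $d$.
\end{example}

\begin{remark}
The sums of trefoils and Theorem \ref{thalg} show that the exponent $3/2$ in
Theorem \ref{thlow} cannot be lowered, even for curves whose real locus is connected.
\end{remark}

\section{Proof of Theorem \ref{cube}}\label{proofs}
Fix a diagram of $K$ with $N$ crossings on an oriented sphere $S$.
We shall cut $S$ recursively into pieces, put the pieces in disjoint boxes, and join them by cables.

We never have to follow the knot type during this construction, because we embed the sphere
together with the diagram. By Alexander's theorem, a tame sphere in $\SS^3$ is unknotted.
So, for any tame embedding of $S$, pushing the upper strand of each crossing to the positive
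side of $S$ gives a knot isotopic to $K$.

\subsection*{Cutting the diagram}
A {\em piece} is a compact subsurface $R\subset S$, not necessarily connected, whose boundary
is transverse to the diagram and avoids the crossings. We write $n(R)$ for its number of
crossings, $w(R)$ for the number of points of the diagram on $\partial R$, and $h(R)$ for the
number of its boundary circles. If $R$ is connected, the components of $S\setminus R$ are
discs, which we call its {\em holes}.

Our first lemma is a form of the circle separator theorem of Miller, Teng, Thurston and
Vavasis (\cite{MTTV}).

\begin{lemma}\label{sep}
Let $R$ be a connected piece, and let $X\subset S$ be a finite set of at least five points.
There is a simple closed curve, avoiding $X$ and the crossings, such that:
\begin{itemize}
\item each of its sides contains at most three quarters of $X$;
\item it meets each hole in at most one arc;
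\item it crosses the diagram inside $R$ transversally, in at most $c\sqrt{n(R)+w(R)+h(R)}$ points.
\end{itemize}
\end{lemma}
\Pf
Take the part of the diagram contained in $R$, and contract each hole to a vertex.
By subdividing the edges and adding vertices and edges, complete this graph to a simple
triangulation with $m\le c\,(n+w+h)$ vertices, in which no two holes are adjacent.
Koebe's theorem realizes the triangulation by a packing of $m$ round discs.
After a homeomorphism of $S$, the holes are some of these discs, and the diagram crosses each
other disc along at most four radii.

There is a point of the open unit ball such that every closed half-space containing it
contains at least a quarter of $X$ (a centrepoint). A M\"obius transformation moves this
point to the centre. Then almost every great circle has the first two properties.
A random great circle meets a disc of angular radius $\rho$ with probability at most $\rho$.
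The discs are disjoint, so $\sum\rho^2\le c$ and $\sum\rho\le c\sqrt m$.
Hence some great circle in general position meets at most $c\sqrt m$ discs.
\EPf

Such a curve cuts $R$ into two connected pieces. The boundary circles that it does not meet
are left intact, and each of the two pieces has exactly one other boundary circle.

We say that a piece is {\em admissible} if $w(R)\le w_0\sqrt{n(R)}$ and $h(R)\le h_0$, where
$w_0$ and $h_0$ are the constants of the next lemma. The sphere $S$ is admissible.

\begin{lemma}\label{split}
There are constants $w_0,h_0,n_0$ with the following property.
Let $R$ be an admissible piece with $n\ge n_0$ crossings.
Then $R$ contains a graph $\Gamma\supset\partial R$, transverse to the diagram and with a
bounded number of edges, such that the complement of a thin neighbourhood $\Sigma$ of $\Gamma$
is the disjoint union of two admissible pieces $R_1,R_2$ with
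$$0.48\,n\le n(R_i)\le0.52\,n,\qquad n(R_1)+n(R_2)=n.$$
\end{lemma}
\Pf
Put $\eta=10^{-4}$. We consider three kinds of items: the crossings of $R$, the points of the
diagram on $\partial R$, and the circles of $\partial R$ that are still intact.
Their numbers are at most $n$, $w_0\sqrt n$ and $h_0$.
We call a component {\em heavy} if, for some kind, it carries more than $\eta$ times this bound.
We take $n_0,w_0,h_0\ge4/\eta$, so that a heavy component carries at least five items of that kind.

We treat the three kinds in turn, cutting the heavy components by Lemma \ref{sep}.
A circle is represented by a point of its hole.
At each stage at most $1/\eta$ components are heavy for the given kind, and each cut
multiplies their load by at most $3/4$. So no component is heavy after $q$ cuts, where $q$
depends only on $\eta$.

These cuts leave at most $2q$ new boundary circles. They create at most $c_1\sqrt n$ new
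boundary points. The constant $c_1$ does not depend on $w_0$ and $h_0$, provided that $n_0$
is so large that $w_0\sqrt n+h_0\le n$.

Now assign each component independently to $R_1$ or $R_2$, with probability $\frac12$.
For a kind of item with bound $T$, the number of items in $R_1$ has variance at most $\eta T^2/4$.
By Chebyshev's inequality, it differs from its mean by more than $0.02\,T$ with probability at
most $1/16$. So there is an assignment with $0.48\,n\le n(R_i)\le0.52\,n$ and
$$w(R_i)\le(0.52\,w_0+c_1)\sqrt n,\qquad h(R_i)\le0.52\,h_0+2q.$$
Since $\sqrt{0.48}>0.69$, both pieces are admissible if $w_0\ge6c_1$ and $h_0\ge5q$.
We let $\Gamma$ be the union of $\partial R$ and the cuts.
Each cut consists of at most $h_0+2q$ arcs, so $\Gamma$ has a bounded number of edges.
\EPf

\subsection*{Cables}
A {\em row} is a list of distinct points of $\ZZ^2$ whose abscissae do not decrease.
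We think of its $i$-th point as shifted by $(i\eps,0)$, with $\eps$ very small, so that the
abscissae increase strictly. A tangle between two rows, in two horizontal planes, then has a
diagram in the $xz$-plane. Any motion that keeps the abscissae in increasing order gives the
trivial braid. A row of $\ell^2$ points fits in a square of side $\ell$, and this is where we
save space.

We call a tangle {\em elementary} if it is a half twist, of either sign, on a set of
consecutive strands, or a family of nested caps or cups on consecutive strands.
The other strands are vertical.

\begin{lemma}\label{cable}
Let $T$ be a product of $k\ge1$ elementary tangles, with at most $\ell^2$ strands at each level.
Let its two ends be given rows in $[1,\ell]^2$. Then $T$ is isotopic, with fixed ends, to a
lattice tangle in a box of dimensions $c\ell\times c\ell\times ck\ell$.
\end{lemma}
\Pf
We move points of $\ZZ^2$ in {\em rounds}, with $z$ as time. In a round each point stays in
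place or moves to a neighbouring lattice point, without collisions.
A round can be drawn with edges of $\frac12\ZZ^3$, as two horizontal half-steps each followed
by a vertical one. We allow such edges from now on, and double all coordinates at the end of
the construction.
\pn
{\em Changing the row.}
We claim that two rows of the same length in $[1,L]^2$ are joined by the trivial braid in
$O(L)$ rounds, inside a square of side $O(L)$.

First we spread out the columns and close up the gaps in each of them. We sort each column by
the odd-even transposition algorithm, so that the ordinates increase along the list.
At each exchange the earlier point passes on the left. This is homotopic to a vertical motion
of the shifted points, so it gives the trivial braid.
After enlarging $L$ by a constant factor, we may thus suppose that both rows have increasing columns.

Divide the list into maximal blocks of points having the same initial column and the same
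final column. There are at most $2L$ blocks.
All blocks move to the right at unit speed, the $j$-th one stopping in column $L+j$.
Each point then moves vertically at unit speed to its final ordinate.
Lastly we perform, in reverse, the horizontal motion belonging to the final row.
The order of the abscissae is preserved, and there is no collision. This proves the claim.
\pn
{\em Half twists.}
We change the row so that the strands to be twisted lie in a square of side $O(\ell)$, with the
earlier strands to its left and the later strands to its right.
Each concentric ring of the square then turns by half its length, in $O(\ell)$ rounds.
This motion is homotopic to the rotation by $\pm\pi$, which is the half twist.
\pn
{\em Caps and cups.}
We change the row so that the points to be joined are symmetric in pairs about a line
$x={\rm const}$, the other strands lying further away on both sides.
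We join each pair by three segments in a plane $y={\rm const}$, rising to a height equal to
their distance from this line. These arcs are disjoint, and their diagram is the family of
nested caps. Cups are obtained in the same way.
\EPf

Suppose that a row is divided into consecutive intervals, some of which may be empty.
To each interval we attach a clockwise circle, made of an $x$-monotone arc through its points
and a return arc below it. We take these circles over disjoint intervals of the $x$-axis,
and call them {\em standard circles}.

\begin{lemma}\label{junction}
Let $\Sigma$ be as in Lemma \ref{split}. Identify $\partial R_1\cup\partial R_2$ with standard
circles in the plane $z=0$, respecting the orientations, so that the points of the diagram form a row.
This identification extends to an embedding of $\Sigma$ in $\RR^2\times[0,1]$ which takes
$\partial R$ to standard circles in the plane $z=1$.
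The arcs of the diagram in $\Sigma$ then form a product of a bounded number of elementary
tangles, with $O(\sqrt n)$ strands at each level.
\end{lemma}
\Pf
The arcs in $\Sigma$ form one parallel family for each edge of $\Gamma$.
Replace each family by a thin band. The surface with its bands has one of finitely many
topological types. For each type, choose a Morse function on $\Sigma$ equal to $0$ on
$\partial R_1\cup\partial R_2$ and to $1$ on $\partial R$, and generic on the cores of the bands.
Its level sets are oriented circles with $O(\sqrt n)$ marked points.
They undergo a bounded number of changes: birth or death of an empty circle, a saddle, or a
family of nested caps or cups.

We draw the levels as standard circles, using two kinds of isotopies between the changes.
The first exchanges two adjacent circles. On the marked points, it makes one block of
strands pass the next one. This is a half twist of their union, followed by an opposite half
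twist of each block. The second isotopy changes the starting point of a circle, by sliding an
initial block of points along the return arc. It is an exchange of blocks, preceded and
followed by a half twist of the moving block.

With a bounded number of these isotopies, we bring each change into standard position.
A saddle then concatenates two adjacent intervals, or splits one interval in two, and does
not move the points. Caps and cups involve consecutive points, and so are elementary.
The moving circles sweep out the required embedding.
\EPf

\subsection*{Filling the boxes}
All boxes have sides parallel to the axes. We call a box {\em fat} if the ratio of any two of
its sides is at most $3$. Put $\ell(n)=\lceil w_0^{1/2}n^{1/4}\rceil$.

Let $R$ be an admissible piece with $n$ crossings.
A {\em model} of $R$ in a box $Q$ is a proper tame embedding $R\subset Q$ with two properties.
\begin{itemize}
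\item The oriented boundary $\partial R$ consists of standard circles on one face of $Q$,
and the points of the diagram on them form a row in a square of side $\ell(n)$.
We call this square the {\em port}.
\item The tangle carried by $R$ is isotopic in $Q$, with fixed ends, to a lattice tangle.
\end{itemize}

\begin{proposition}\label{model}
There are constants $A,B,n_0$ with the following property. Put
$$v(n)=A\,(n-B\,n^{11/12}).$$
Every admissible piece with $n\ge0.48\,n_0$ crossings has a model in every fat box of volume
at least $v(n)$, with its port on any prescribed face.
\end{proposition}
\Pf
We shall choose $B$ first. Then we enlarge the constant $n_0$ of Lemma \ref{split} so that
$Bn^{-1/12}\le\frac1{10}$ for $n\ge0.48\,n_0$. Finally we choose $A\ge2$.
In particular $v(n)\ge n$.

There are finitely many types of admissible pieces with $n<n_0$. Each has a model in a
sufficiently large box, so the statement holds for them if $A$ is large.

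Suppose that $n\ge n_0$. Let $R_1,R_2,\Sigma$ be given by Lemma \ref{split}, and put $n_i=n(R_i)$.
Let $Q$ be a fat box of volume at least $v(n)$. Its sides are at least $\frac13n^{1/3}$.
Let $Q'$ be the concentric box obtained by a homothety of ratio $1-c_2n^{-1/12}$.
The margin $Q\setminus Q'$ has thickness at least $\frac16c_2n^{1/4}$.

There is an absolute constant $\kappa>0$ such that
$n_1^{11/12}+n_2^{11/12}\ge(1+\kappa)n^{11/12}$. We take $B=3c_2/\kappa$. Then
$${\rm vol}\,Q'\ \ge\ v(n)-3c_2A\,n^{11/12}\ \ge\ v(n_1)+v(n_2).$$
Cut the longest side of $Q'$ in the ratio $v(n_1):v(n_2)$, which lies between $\frac12$ and $2$.
We get two fat boxes $Q_1,Q_2$, with ${\rm vol}\,Q_i\ge v(n_i)$.
By induction $R_i$ has a model in $Q_i$, with its port on $\partial Q'$.

Extend each port into the margin by a beam of square cross-section, along a path with right
angles. The beam carries the product of the standard circles with an interval, and the strands
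follow parallel lattice paths in it. If necessary we turn its cross-section by a multiple of
$\pi/2$, moving the concentric rings as in Lemma \ref{cable}.
We lead the two beams side by side to the bottom of a small box in the margin.
There their two rows form a single row.

In this small box we embed $\Sigma$ by Lemma \ref{junction}.
By Lemma \ref{cable}, its tangle can be drawn in the lattice in a box of side $O(n^{1/4})$, with
its upper row in a square of side $\ell(n)$. A last beam leads this square to the prescribed
face of $Q$.

The three beams have width $O(n^{1/4})$. Hence they and the small box fit disjointly in the
margin if $c_2$ is large enough, independently of $A$, $B$ and $n_0$.
The surfaces $R_1$, $R_2$, $\Sigma$ and the annuli in the beams together form a model of $R$.
\EPf

\noindent{\em End of the proof of Theorem \ref{cube}.}
There are finitely many knots with $N<n_0$, so we may suppose $N\ge n_0$.
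Apply Proposition \ref{model} to the piece $S$ and a cube of volume $AN$.
We obtain an embedded sphere whose diagram represents a lattice knot in this cube.
As we saw at the beginning of this section, this knot is $K$.
\EPf

\end{document}
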